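\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\title{On the biregular Severi problem for fibrations}
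\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A projective manifold can carry infinitely many fibrations, with infinitely many different bases. We prove that the smooth bases fall into finitely many isomorphism classes once the degree of the pulled-back canonical class is bounded from below. In particular, a projective variety fibres over only finitely many non-uniruled manifolds. For Calabi--Yau manifolds this answers a question of X.~Li and Z.~Li. When the bases have finite fundamental group, the fibrations themselves are finite in number. No conjecture of the minimal model program is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{fibration} of a normal complex projective variety $X$ is a surjective morphism $f\colon X\to Y$ with connected fibres onto a normal projective variety, called its \emph{base}. Birational morphisms are allowed. Two fibrations are \emph{equivalent} if they differ by an isomorphism of the bases. A fibration is determined up to equivalence by a rational face of the nef cone, so $X$ has countably many fibrations. There are often infinitely many, as for the square of an elliptic curve.

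By the theorems of de Franchis and Severi, a curve maps onto finitely many curves of genus at least two, and in finitely many ways. In higher dimension, a variety dominates finitely many birational classes of varieties of general type. This was the Iitaka--Severi conjecture; it follows from Maehara's theorem \cite{Mae83} and the boundedness of pluricanonical maps \cite{HM06,Tak06}. The finiteness of the maps to a fixed target is due to Kobayashi--Ochiai \cite{KO75}. For targets which are not of general type, isogenies of elliptic curves show that the fibres must be assumed connected. One is led to the following question.

\begin{prob}[Biregular Severi problem]\label{prob:severi}
Let $X$ be a normal projective variety, and consider the fibrations of $X$ whose base is a non-uniruled manifold.
\begin{enumerate}[label={\rm(\arabic*)}]
\item Do their bases fall into finitely many isomorphism classes?
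\item For which bases are the fibrations finite in number, up to equivalence?
\end{enumerate}
\end{prob}

If $X$ has numerically trivial canonical class, the finiteness of its bases is predicted by the Morrison--Kawamata cone conjecture (see \cite{Tot10}), through the action of the automorphism group of $X$. For an arbitrary $X$ there is no such group, and few cases have been treated. For abelian bases, item (1) follows from a theorem of Lenstra--Oort--Zarhin \cite{LOZ96}. Tsai proved it for birational morphisms from a threefold of general type; see the discussion in \cite[Section~1]{LL26}. Recently, X.~Li and Z.~Li \cite{LL26} studied the isomorphism classes of log canonical models of a fixed variety, and proved their finiteness for minimal surfaces. They ask whether the finiteness of abelian targets extends to Calabi--Yau targets \cite[Section~3.3]{LL26}.

Our main result gives a positive answer to item (1). It also applies to uniruled bases, under a numerical condition which cannot be omitted.

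\begin{thm}\label{thm:severi}
Let $X$ be a projective manifold of dimension $n$, let $H$ be an ample class on $X$, and let $c\in\R$. Up to isomorphism, there are only finitely many projective manifolds $Y$ which are the base of a fibration $f\colon X\to Y$ with
\begin{equation}\label{eq:degree}
f^*K_Y\cdot H^{n-1}\geq -c .
\end{equation}
In particular, up to isomorphism, only finitely many non-uniruled manifolds are bases of fibrations of a given normal projective variety.
\end{thm}

The second assertion follows from the first, applied to a resolution with $c=0$, because a non-uniruled manifold has pseudo-effective canonical class \cite{BDPP13}. The next statement lists cases in which the maps are finite in number. Item \ref{it:pi1} covers simply connected Calabi--Yau manifolds, irreducible holomorphic symplectic manifolds and Enriques manifolds.

\begin{thm}\label{thm:defranchis}
Let $X$, $H$ and $c$ be as above. Up to equivalence, there are only finitely many fibrations $f\colon X\to Y$ of each of the following kinds:
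\begin{enumerate}[label={\rm(\roman*)}]
\item\label{it:pi1} $Y$ is a manifold with finite fundamental group, and \eqref{eq:degree} holds.
\item\label{it:chern} $Y$ is a manifold with a non-zero Chern number, and \eqref{eq:degree} holds.
\item\label{it:bir} $f$ is birational, and $Y$ is non-uniruled with $\Q$-factorial terminal singularities.
\end{enumerate}
\end{thm}

To prove Theorem~\ref{thm:severi}, we take infinitely many fibrations $f_s\colon X\to Y_s$ and form the quotient $X\dashrightarrow Z$ by chains of their fibres. After passing to a subfamily, the general fibres of $Y_s\dashrightarrow Z$ have trivial first Chern class. The main point is that they are \'etale quotients of abelian varieties. To see this, we differentiate twice the cohomological relations satisfied by a polarization and a volume form of the base. This gives the equality case of an $L^2$ estimate, and so produces parallel vector fields for the Ricci-flat metric.

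We then compare these torus quotients on a common Galois cover, using a finite-index group of automorphisms which commute with the Galois group. This device was used for the cone conjecture by Pacienza--Sarti \cite{PS26} and, for quotients of abelian varieties, by Monti--Quedo \cite{MQ24}. It shows that infinitely many of the $Y_s$ are birational to each other. To obtain isomorphisms, we prove that the abelian fibres do not degenerate, and that a single abelian scheme maps regularly onto infinitely many $Y_s$. A finiteness result for generically finite morphisms completes the argument. Theorem~\ref{thm:defranchis} is deduced in Section~\ref{sec:further}, where we also discuss the hypotheses.

Our results concern morphisms. They answer \cite[Question~1.5]{LL26}, on the smooth log canonical models of a minimal manifold, only for those models which are non-uniruled and reached by a morphism.

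\section{Preliminaries}

We work over $\C$, and manifolds are connected. We write $N^1(X)$ for the real N\'eron--Severi space. A prime divisor is \emph{exceptional} for a surjective morphism if its image has codimension at least two. To \emph{shrink} an infinite index set is to replace it by an infinite subset.

\subsection{Semialgebraic sets}
We regard real Grassmannians and complex projective spaces as affine real algebraic varieties.

\begin{lem}\label{lem:semialg}
Let $\cS$ be a semialgebraic subset of an affine real algebraic variety, and let $\phi$ be a regular map from this variety to another one. Let $S\subset\cS$. Assume that $(\phi\circ\gamma)'(0)=0$ for every real-analytic arc $\gamma$ in $\cS$ with $\gamma(0)\in S$. Then $\phi(S)$ is finite.
\end{lem}

\begin{proof}
Partition $\cS$ into finitely many connected Nash manifolds on each of which $\phi$ has constant rank; see \cite[Chapters 2 and 9]{BCR98}. On a piece which meets $S$ this rank is zero, so $\phi$ is constant there.
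\end{proof}

\subsection{Basic facts on fibrations}

\begin{lem}\label{lem:bounded}
Let $X$, $H$ and $c$ be as in Theorem~\ref{thm:severi}. Consider all surjective morphisms $f\colon X\to Y$ onto projective manifolds which satisfy \eqref{eq:degree}. The classes $f^*K_Y\in N^1(X)$ form a finite set, and only finitely many prime divisors of $X$ are exceptional for at least one such $f$.
\end{lem}

\begin{proof}
Fix $m=\dim Y\geq1$. Let $D$ be the divisor of zeros of $f^*K_Y\to\Omega^m_X$. Then $f^*K_Y+D$ is a saturated subsheaf of $\Omega_X^m$ of degree at least $-c$. Such subsheaves form a bounded family, by Grothendieck's lemma \cite[Lemma~1.7.9]{HL10}. Hence $D$ has bounded degree, and there are finitely many possibilities for the classes of $D$, of its components, and of $f^*K_Y$.

Along an exceptional divisor $df$ has rank less than $m$, so such a divisor is a component of $D$. A prime divisor $E$ is $f$-exceptional if and only if $E\cdot A^{m-1}\cdot H^{n-m}=0$, where $A$ is the pull-back of an ample class. Thus, if a numerical class contains an $f$-exceptional prime divisor, all prime divisors in that class are $f$-exceptional, and so they are finite in number.
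\end{proof}

Let $\Sigma$ be a finite set of fibrations of a projective manifold $X$. A \emph{$\Sigma$-chain} is a sequence of points in which any two consecutive terms lie in a fibre of some member of $\Sigma$. The pairs joined by a chain of length at most $k$ form a closed subset $R_k\subset X\times X$. The union of the $R_k$ is an equivalence relation, whose classes we call \emph{$\Sigma$-classes}.

By Campana's theorem (\cite{Cam81}, \cite[Theorem~IV.4.16]{Kol96}), there are a dense open subset $X^0\subset X$ and a proper surjective morphism $\pi\colon X^0\to Z$ whose fibres are $\Sigma$-classes. Restricting to an open subset of $Z$, we take $\pi$ smooth. We call it the \emph{quotient} by $\Sigma$, and denote its relative dimension by $e(\Sigma)$. If $\Sigma\subset\Sigma'$, then $e(\Sigma)\leq e(\Sigma')$. In case of equality the two quotients have the same general fibres, as these are irreducible.

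\begin{lem}\label{lem:chain}
If $\kappa\in N^1(X)$ is pulled back from the base of every member of $\Sigma$, then $\kappa$ is numerically trivial on the fibres of $\pi$.
\end{lem}

\begin{proof}
Let $f\in\Sigma$ and $\kappa=f^*\kappa_Y$. If $\kappa$ is numerically trivial on a closed set $F$, then $\kappa_Y$ is numerically trivial on $f(F)$, hence so is $\kappa$ on $f^{-1}(f(F))$. By induction $\kappa$ is numerically trivial on each $R_k(x)$. Since $\C$ is uncountable, the fibre of $\pi$ through $x$ equals $R_k(x)$ for large $k$.
\end{proof}

\subsection{Basic facts on manifolds with trivial first Chern class}\label{ss:cy}
Let $Y$ be a projective manifold of dimension $m$ with $K_Y\equiv0$. By Yau's theorem, every ample class contains a Ricci-flat K\"ahler form $\omega_Y$. By \cite{Bea83a,Bea83b}, there is a Galois \'etale cover $B\times W\to Y$, where $B$ is an abelian variety and $W$ is simply connected, with $K_W$ trivial and $H^0(W,T_W)=0$. The Galois group $\Gamma$ acts on each factor. We call the fibration $Y\to W/\Gamma$ the \emph{reduction} of $Y$, and put $w=\dim W$. We have $w=0$ exactly when $Y$ is an \'etale quotient of an abelian variety, or equivalently when $c_2(Y)=0$ in real cohomology.

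The bundle $\Omega^1_W$ descends to a parallel subbundle $U_Y\subset\Omega^1_Y$. The line bundles $L_Y=K_Y^{-1}$ and $M_Y=(\det U_Y)^{-1}$ are torsion, hence unitary flat. We have tautological parallel forms
\[
\sigma_Y\in H^0(Y,\Omega^m_Y\otimes L_Y),\qquad \mu_Y\in H^0(Y,\Omega_Y^w\otimes M_Y).
\]
The metric is real-analytic, so a local parallel vector field on $W$ extends to $W$, and is therefore zero. Consequently $U_Y$ annihilates every local parallel vector field on $Y$.

Let $f\colon X\to Y$ be a fibration of a projective manifold, smooth over a dense Zariski open subset $Y^\circ$, and put $X^\circ=f^{-1}(Y^\circ)$.

\begin{rmk}\label{rmk:descend}
Let $N$ be a unitary flat line bundle on $Y$. If $\beta\in H^0(X,\Omega_X^p\otimes f^*N)$ lies in $f^*(\Omega_Y^p\otimes N)$ over $X^\circ$, then $\beta$ is the pull-back of a holomorphic form on $Y$. Indeed, $\beta$ descends to $Y^\circ$ because the fibres are compact and connected. If $\omega_X$ is a K\"ahler form on $X$, the squared $L^2$ norm of the descended form is a constant multiple of $\int_X\beta\wedge\bar\beta\wedge f^*\omega_Y^{m-p}\wedge\omega_X^{n-m}$. This is finite, so the form extends to $Y$.
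\end{rmk}

\subsection{Generically finite morphisms}
The following result is related to an observation of Meng--Zhang \cite{MZ20}, who used intersection polynomials to show that finitely many contractible extremal rays have a given exceptional locus.

\begin{prop}\label{prop:genfinite}
Let $V$ be a projective manifold, let $E_1,\dots,E_k$ be prime divisors on $V$, and let $\Pi\subset N^1(V)$ be a subspace. Consider the generically finite surjective morphisms $p\colon V\to Y$, with $Y$ normal and projective, whose exceptional divisors are exactly the $E_j$ and which satisfy $p^*N^1(Y)+\sum\R E_j=\Pi$. Then the subspaces $p^*N^1(Y)$ form a finite set.
\end{prop}

\begin{proof}
Let $n=\dim V$ and let $H$ be ample on $V$. We may fix the numbers $d_j=\dim p(E_j)\leq n-2$. Let $A$ be the pull-back by $p$ of an ample divisor. If $D=\sum a_jE_j\neq0$ and $e=\max\{d_j: a_j\ne0\}$, then
\begin{equation}\label{eq:neg}
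\sum_{d_j=e}a_j\,E_j\cdot D\cdot A^e\cdot H^{n-e-2}=D^2\cdot A^e\cdot H^{n-e-2}<0 .
\end{equation}
To see this, cut $V$ by general members of multiples of $A$ and $H$. On the resulting surface $D$ is a non-zero divisor supported on contracted curves, whose intersection form is negative definite. In particular, $\Pi=p^*N^1(Y)\oplus\bigoplus\R E_j$.

Let $\cS$ be the set of complements $\Lambda$ of $\bigoplus\R E_j$ in $\Pi$ such that
\[
A^{d_j+1}\cdot E_j\cdot H^{n-d_j-2}=0\qquad\text{for all }A\in\Lambda\text{ and all }j .
\]
This semialgebraic set contains every $p^*N^1(Y)$. Take an arc $\Lambda_t$ in $\cS$ starting at $p^*N^1(Y)$, and let $A$ be as above. Write $A+\sum a_j(t)E_j\in\Lambda_t$, and put $D=\sum a_j'(0)E_j$. Differentiation gives $A^{d_j}\cdot D\cdot E_j\cdot H^{n-d_j-2}=0$ for all $j$. By \eqref{eq:neg}, $D=0$. The classes $A$ span $\Lambda_0$, so the arc has zero derivative. We conclude by Lemma~\ref{lem:semialg}.
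\end{proof}

\begin{cor}\label{cor:genfinite}
Let $V$ be a projective manifold, and let $p_i\colon V\to Y_i$, for $i\geq1$, be generically finite surjective morphisms onto normal $\Q$-factorial projective varieties. Assume that they all have the same exceptional divisors, and that $p_{i+1}=\psi_i\circ p_i$ for some rational maps $\psi_i$. Then, for some $i<j$, the induced map $Y_i\dashrightarrow Y_j$ is a finite morphism.
\end{cor}

\begin{proof}
Let $\Pi_i$ be the span of $p_i^*N^1(Y_i)$ and of the exceptional divisors. If $A$ is a Cartier divisor on $Y_{i+1}$, then $p_{i+1}^*A-p_i^*(\psi_i^*A)$ is exceptional, since $\psi_i$ is defined in codimension one. Thus $\Pi_{i+1}\subset\Pi_i$, and the sequence is eventually constant. By Proposition~\ref{prop:genfinite}, we have $p_i^*N^1(Y_i)=p_j^*N^1(Y_j)$ for some $i<j$. Then $p_i$ and $p_j$ contract the same curves, so the image of $V$ in $Y_i\times Y_j$ is finite over both factors. It is birational to the normal variety $Y_i$, hence isomorphic to it.
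\end{proof}

\section{Proof of Theorem~\ref{thm:severi}}

In this section $X$ is a projective manifold of dimension $n$, and $\omega_X$ is a K\"ahler form in a rational ample class.

\subsection{Bases with trivial first Chern class}

\begin{prop}\label{prop:rigid}
Consider all fibrations $f\colon X\to Y$ onto manifolds with $K_Y\equiv0$, and compose each with the reduction of $Y$. The resulting fibrations define only finitely many foliations on $X$.
\end{prop}

We fix $m$, $w\geq1$ and the Picard number $r$ of $Y$, and put $d=n-m$. Set $\sigma=f^*\sigma_Y$ and $\mu=f^*\mu_Y$. The foliation in question is the kernel of $\mu$.

\begin{lem}\label{lem:twist}
The line bundles $f^*L_Y$ and $f^*M_Y$ belong to a finite subset of\/ $\Pic(X)$.
\end{lem}

\begin{proof}
We use the derivative argument of \cite{GL87}. Suppose that infinitely many bundles $L=f^*L_Y$ occur. Their Zariski closure has a component of positive dimension. Choose one of these $L$ which is a smooth point of the component, and at which $h^0(\Omega_X^m\otimes L)$ takes its generic value. Then $\sigma$ deforms to first order in a non-zero direction of $H^1(X,\cO_X)$. So there is a holomorphic $1$-form $\beta\neq0$ such that $\bar\beta\wedge\sigma$ is $\bar\partial$-exact.

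If $d\geq 1$, Stokes' theorem gives $\int_X\beta\wedge\bar\beta\wedge\sigma\wedge\bar\sigma\wedge\omega_X^{d-1}=0$. Hence $\beta\wedge\sigma=0$, which is also true if $d=0$. By Remark~\ref{rmk:descend}, $\beta=f^*\beta_Y$. The form $\bar\beta_Y\wedge\sigma_Y$ is parallel and non-zero, so its cohomology class is non-zero. But $f^*$ is injective on cohomology with unitary flat coefficients, a contradiction.

For $M_Y$ the same argument gives $\beta=f^*\beta_Y\ne0$ with $\beta_Y\wedge\mu_Y=0$. Then $\beta_Y$ is a section of $U_Y$, which is impossible as $H^0(W,\Omega^1_W)=0$.
\end{proof}

We may therefore fix $L=f^*L_Y$ and $M=f^*M_Y$. Let $\cS$ be the set of triples
\[
(\Lambda,[\sigma],[\mu])\in\Gr(r,N^1(X))\times\IP H^0(\Omega^m_X\otimes L)\times\IP H^0(\Omega_X^w\otimes M)
\]
with the following properties:
\begin{itemize}
\item for every $A\in\Lambda$, the cohomology classes $A^{m+1}$ and $A\cdot\sigma$ vanish;
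\item at every point of $X$, the forms $\mu$ and $\sigma$ satisfy the Pl\"ucker equations of a flag of subspaces of dimensions $w\leq m$.
\end{itemize}
This is a real algebraic set, and each $f$ gives a point $(f^*N^1(Y),[\sigma],[\mu])$ of it. By Lemma~\ref{lem:semialg}, it is enough to show that $[\mu_t]$ has zero derivative along any arc $(\Lambda_t,[\sigma_t],[\mu_t])$ in $\cS$ starting at such a point.

Fix such an arc. Put $\omega=f^*\omega_Y$, and choose $A_t\in\Lambda_t$ analytic in $t$ with $A_0=A=[\omega]$. Primes denote derivatives at $t=0$, and $\tau=\sigma'$. We normalize the metric of $L$ so that $i^{m^2}\sigma\wedge\bar\sigma=\omega^m/m!$.

Over $X^\circ$, the form $\sigma$ defines the subbundle $V=f^*\Omega^1_Y$ of $\Omega^1_X$, and $\tau$ lies in $(\bigwedge^{m-1}V)\wedge\Omega^1_X$. The derivative of the subspace defined by $\sigma_t$ is a holomorphic map $v\colon V\to\Omega^1_{X^\circ/Y^\circ}$. We view it as a section
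\[
v=\sum_j\partial_{y_j}\otimes v^j\in H^0(Y^\circ,T_Y\otimes\cE),\qquad \cE=f_*\Omega^1_{X^\circ/Y^\circ}.
\]
Write $\omega_Y=i\sum g_{j\bar l}\,dy_j\wedge d\bar y_l$, and set $u=\sum g_{j\bar l}\,v^j\,d\bar y_l$.

\begin{lem}\label{lem:closed}
Assume $d\geq1$. The $1$-form $u-\bar u$ on $Y^\circ$, with values in $R^1f_*\C$, is closed for the Gauss--Manin connection.
\end{lem}

\begin{proof}
Differentiating $A_t^{m+1}=0$ and $A_t\sigma_t=0$ twice, we get in cohomology
\begin{gather*}
A^mA'=0,\qquad A^mA''+mA^{m-1}A'^2=0,\\
A'\sigma+A\tau=0,\qquad A''\sigma+2A'\tau+A\sigma''=0 .
\end{gather*}
Put $\psi=\omega_X^{d-1}$ and $I=i^{m^2}\int_X\omega\wedge\tau\wedge\bar\tau\wedge\psi$. The third relation gives
\begin{equation}\label{eq:pairing}
i^{m^2}\int_XA'\sigma\bar\tau\,\psi=-I .
\end{equation}
Multiply the fourth relation by $\bar\sigma\psi$, and use $A\bar\sigma=0$ and the conjugate of \eqref{eq:pairing}. We find $\int_XA''A^m\psi=2\,m!\,I$. By the second relation,
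\begin{equation}\label{eq:square}
-\frac1{(m-1)!}\int_XA'^2A^{m-1}\psi=2I .
\end{equation}

For small $\eps>0$, let $\omega_\eps=\omega+\eps\omega_X$, and let $\alpha_\eps$ be the $\omega_\eps$-harmonic form in the class $A'$. We take pointwise norms with respect to $\omega_\eps$, and integrate against
\[
d\nu=(d-1)!\,\eps^{1-d}\,\omega_\eps^n/n! ,
\]
whose total mass is $O(\eps)$. The trace of $\alpha_\eps$ is constant on $X$, and is bounded as $\eps\to0$ because $A^mA'=0$. We have
\[
\alpha_\eps^2\wedge\frac{\omega_\eps^{n-2}}{(n-2)!}=\bigl((\tr\alpha_\eps)^2-|\alpha_\eps|^2\bigr)\frac{\omega_\eps^n}{n!}.
\]
Integrating, and using $A^mA'=0$ and \eqref{eq:square}, we obtain
\begin{equation}\label{eq:normalpha}
\int|\alpha_\eps|^2d\nu=2I+O(\eps).
\end{equation}

In the rest of this proof the index $j$ is at most $m$, and the index $k$ is greater than $m$. At a point of $X^\circ$, choose an $\omega_X$-orthonormal coframe $(\zeta_p)$ with $\omega=i\sum_j\ell_j\zeta_j\wedge\bar\zeta_j$. Then $e_j=\sqrt{\ell_j+\eps}\,\zeta_j$ and $e_k=\sqrt\eps\,\zeta_k$ form an $\omega_\eps$-orthonormal coframe. Put $\lambda_j=\ell_j/(\ell_j+\eps)$ and $e=e_1\wedge\dots\wedge e_m$. Let $e_{jk}$ be obtained from $e$ by replacing $e_j$ with $e_k$. Write
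\[
\sigma=a\,e,\qquad\tau=b\,e+\sum t_{jk}\,e_{jk},\qquad\alpha_\eps=i\sum\alpha_{p\bar q}\,e_p\wedge\bar e_q .
\]
Here $|a|^2=\prod\lambda_j\leq1$. Since $\omega\wedge\sigma=0$ and $\omega^2\wedge\tau=0$, expanding the powers of $\omega_\eps$ gives
\begin{gather*}
\int\Bigl(|b|^2+\sum|t_{jk}|^2\Bigr)d\nu=I+O(\eps),\qquad
\int\sum\lambda_j|t_{jk}|^2\,d\nu=I,\\
\int a\Bigl(\bar b\sum\alpha_{k\bar k}-\sum\bar t_{jk}\,\alpha_{k\bar j}\Bigr)d\nu=-I ,
\end{gather*}
the last identity being \eqref{eq:pairing}. The first two imply $\int|b|^2d\nu=O(\eps)$. With \eqref{eq:normalpha}, the third then gives $\int a\sum\bar t_{jk}\alpha_{k\bar j}\,d\nu=I+O(\sqrt\eps)$.

Let $\xi_\eps$ be the sum of $i\sum\bar a\,t_{jk}\,e_k\wedge\bar e_j$ and its conjugate. The preceding estimates yield
\[
\int|\alpha_\eps-\xi_\eps|^2d\nu\leq2I-4I+2I+O(\sqrt\eps)=O(\sqrt\eps).
\]
On a compact subset of $X^\circ$, the measure $d\nu$ is comparable with $\eps\,\omega_X^n$, while $e_k=\sqrt\eps\,\zeta_k$. So, modulo $V\wedge\bar V$, the forms $\alpha_\eps-\xi_\eps$ tend to zero in $L^2_{\rm loc}(X^\circ,\omega_X)$. Lift $v$ to the $\omega_X$-orthogonal complement of $V$. Then $v(e_j)=\sum_k(t_{jk}/a)e_k$, and $\xi_\eps$ converges locally uniformly to the sum $\xi$ of $i\sum_j\ell_j\,v(\zeta_j)\wedge\bar\zeta_j$ and its conjugate.

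Finally, let $\vartheta$ be a closed $(2d-1)$-form on the preimage of a small ball in $Y^\circ$. The fibre integral $f_*(\alpha_\eps\wedge\vartheta)$ is a closed $1$-form, and the terms in $V\wedge\bar V$ do not contribute to it. Hence its limit $f_*(\xi\wedge\vartheta)$ is closed. Up to a constant, this limit is the pairing of $u-\bar u$ with the flat section $[\vartheta]$ of $R^{2d-1}f_*\C$. Every flat section arises in this way.
\end{proof}

\begin{lem}\label{lem:parallel}
The map $v$ vanishes on $f^*U_Y$.
\end{lem}

\begin{proof}
We may assume $d\geq1$. On $\cE\oplus\bar\cE$ the Gauss--Manin connection is $\nabla+\theta+\bar\theta$, where $\nabla$ is the Chern connection of the Hodge metric and $\theta\colon\cE\to\Omega^1_Y\otimes\bar\cE$ is the Higgs field. For the quotient holomorphic structure on $\bar\cE$, the map $\theta$ is holomorphic. The curvature of $\cE$ in the $k$-th direction is $\theta_k^*\theta_k$, and that of $\bar\cE$ is $-\theta_k\theta_k^*$; see \cite{Gri70}.

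Take the $\cE$-valued $(1,1)$-part of the equation in Lemma~\ref{lem:closed}. In an orthonormal frame of $T_Y$ it reads
\begin{equation}\label{eq:key}
\nabla_kv^l=-\overline{\theta_lv^k}\qquad(1\leq k,l\leq m).
\end{equation}
The holomorphic form $\tau$ is closed. Integrating $\tau\wedge\vartheta$ along the fibres as above, we see that $\sum_j v^j\,\iota_{\partial_{y_j}}\sigma_Y$ is closed too. The $\bar\cE$-part of this equation is
\begin{equation}\label{eq:trace}
\sum_j\theta_jv^j=0 .
\end{equation}

Since $Y$ is Ricci-flat, the Bochner formula and \eqref{eq:key} give
\[
\Delta|v|^2=|\nabla v|^2-|\theta v|^2=0\quad\text{on }Y^\circ .
\]
A subharmonic function on $Y^\circ$ which is bounded above extends to $Y$, and is therefore constant. Applying this to $-|v|^2$, we find that $|v|$ is constant.

We claim that $|\theta v|$ is bounded. Consider a polydisc in which $Y\setminus Y^\circ=\{y_1=0\}$. Every point of $Y^\circ$ near the origin is the centre of a disc of fixed radius contained in $Y^\circ$, in each direction $y_k$ with $k\geq2$. Lift the period map of such a disc to the Siegel space, and move the image of the centre to a fixed point by a real symplectic transformation. By the Schwarz lemma, the disc of half the radius maps into a fixed compact set. The bundle $\cE$ is pulled back from a homogeneous Hermitian bundle, and $|v|$ is constant. So Cauchy's estimates bound $\theta(\partial_{y_k})$ and $\nabla_{\partial_{y_k}}v$ uniformly.

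Choose an orthonormal frame whose last $m-1$ vectors span these directions. Then $\theta_lv^k$ is bounded for $l\geq2$. By \eqref{eq:key}, $\theta_1v^k$ is bounded for $k\geq2$, and by \eqref{eq:trace} so is $\theta_1v^1$. Thus $|\theta v|$ is locally bounded away from an analytic subset of codimension at least two in $Y$. The bundle $\bar\cE$ is seminegative, so $\log|\theta v|$ is quasi-plurisubharmonic, with a uniform constant, unless $\theta v=0$. It therefore extends across that subset and is bounded above. This proves the claim.

A second application of the Bochner formula gives
\[
\Delta|\theta v|^2=|\nabla(\theta v)|^2+\sum_{k,l}|\theta_k^*\theta_lv|^2 .
\]
Hence $|\theta v|$ is constant and $\theta_k^*\theta_kv=0$ for all $k$, so $\theta v=0$. By \eqref{eq:key}, $\nabla v=0$ as well. Thus $v$ is parallel for the product of the Levi-Civita and Gauss--Manin connections. In a flat frame of $R^1f_*\C$, its coefficients are local parallel vector fields on $Y$. These are annihilated by $U_Y$, by Section~\ref{ss:cy}.
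\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
At a point of $X^\circ$, the subspace defined by $\mu_t$ is contained in the one defined by $\sigma_t$. By Lemma~\ref{lem:parallel}, its derivative therefore takes values in $V/f^*U_Y$. In other words, $\mu'$ lies in $(\bigwedge^{w-1}f^*U_Y)\wedge V$. By Remark~\ref{rmk:descend}, $\mu'$ comes from a form on $Y$. The pull-back of this form to $B\times W$ belongs to
\[
H^0(\Omega^w_W)\oplus\bigl(H^0(\Omega_W^{w-1})\otimes H^0(\Omega^1_B)\bigr).
\]
The second summand is zero, because $\Omega_W^{w-1}\cong T_W$. So $\mu'\in\C\mu$, as required.
\end{proof}

\subsection{Torus quotients over a function field}
Let $K'$ be a field, and let a finite group $G$ act on a $K'$-variety by automorphisms of schemes, compatibly with an action on $K'$. We call such an action \emph{semilinear}. Suppose that the variety is an abelian variety $P$. Then each $g\in G$ has the form $x\mapsto g_0(x)+t_g$, where $g_0$ respects the group law and $t_g\in P(K')$. Let $R\subset\End_{K'}(P)$ be the ring of endomorphisms commuting with all the $g_0$. Put $N=|G|$ and $t=\sum_gt_g$.

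\begin{lem}\label{lem:commute}
For every $\rho\in R$, the map $x\mapsto(1+N\rho)(x)-\rho(t)$ commutes with $G$.
\end{lem}

\begin{proof}
Summing $t_{gh}=t_g+g_0(t_h)$ over $h$ gives $Nt_g=t-g_0(t)$. Hence
\[
(1+N\rho)(g_0x+t_g)-\rho(t)=g_0\bigl((1+N\rho)x-\rho(t)\bigr)+t_g .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:descent}
Let $K$ be a finitely generated extension of\/ $\C$, and let $X_K$ be a smooth, projective, geometrically connected $K$-variety. Let $X_K\to Y_{s,K}$, for $s$ in an infinite set $S$, be fibrations whose bases become \'etale quotients of abelian varieties over $\bar K$. After shrinking $S$, there are
\begin{itemize}
\item a connected Galois \'etale cover $\tilde X\to X_K$, with group $G$ and field of constants $K'$, and
\item an abelian variety $T$ over $K'$, with rational $3$-torsion and a semilinear action of $G$,
\end{itemize}
with the following property. If $\tilde X\to T_s\to Y_{s,K}$ is the Stein factorization, then $T_s\to Y_{s,K}=T_s/G$ is \'etale, and $T_s$ is $G$-equivariantly isomorphic to $T$ over $K'$. Moreover, the geometric fibres of $\tilde X\to T_s$ map isomorphically onto those of $X_K\to Y_{s,K}$.
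\end{prop}

\begin{proof}
The translations form a characteristic open subgroup of the \'etale fundamental group of $Y_{s,\bar K}$. The quotient is a finite subgroup of $\GL_{2g}(\Z)$, where $g=\dim Y_{s,K}$, so its order is bounded. The preimage of the translation subgroup in $\pi_1(X_{\bar K})$ has the same index, and is normal in $\pi_1(X_K)$. Since $\pi_1(X_{\bar K})$ is topologically finitely generated, we may assume that this preimage does not depend on $s$.

Let $\tilde X$ be a model of the corresponding cover over a finite Galois extension $K'$ of $K$. Taking $K'$ large, we arrange that $\tilde X\to X_K$ is Galois, that $\tilde X(K')\neq\emptyset$, and that the Albanese variety $P$ of $\tilde X$ has rational $3$-torsion. Over $\bar K$, the cover $\tilde X$ is the pull-back of the minimal abelian variety covering $Y_{s,\bar K}$. So $T_s$ is an abelian variety, \'etale over $Y_{s,K}$, and the last assertion holds. The fibres of $\tilde X\to T_s$ are connected, so $T_s=P/B_s$ for an abelian subvariety $B_s$. In particular its $3$-torsion is rational. The group $G$ acts semilinearly on $P$ and on $T_s$, we have $T_s/G=Y_{s,K}$, and $B_s$ is stable under the linear parts $g_0$.

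Recall from \cite{LOZ96} that the automorphism group of an abelian variety over any field has finitely many orbits on the abelian subvarieties defined over that field. The extension $K'(\tilde X)/K(X_K)$ has Galois group $G$, so the $g_0$ define a descent of $P\otimes K'(\tilde X)$ to $K(X_K)$. As $K'(\tilde X)/K'$ is regular, the descended abelian variety has endomorphism ring $R$. It follows that the $B_s$ lie in finitely many orbits of $R^\times$.

The same is true for the finite-index subgroup of units congruent to $1$ modulo $NR$. If such a unit sends $B_s$ to $B_{s'}$, then Lemma~\ref{lem:commute} provides a $G$-equivariant isomorphism $P/B_s\cong P/B_{s'}$. We shrink $S$ so that the $B_s$ lie in one orbit.
\end{proof}

\subsection{Construction of an abelian scheme}

\begin{prop}\label{prop:structure}
Let $f_s\colon X\to Y_s$, for $s$ in a countably infinite set $S$, be fibrations onto manifolds which satisfy \eqref{eq:degree}. After shrinking $S$, there are a projective manifold $Z'$, a projective abelian scheme $\cT\to Z'$, a finite group $G$ acting semilinearly on its generic fibre $T$, and generically finite surjective morphisms $p_s\colon\cT\to Y_s$ such that:
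\begin{enumerate}[label={\rm(\alph*)}]
\item\label{it:field} $p_s^*\C(Y_s)=\C(\cT)^G$ for all $s$;
\item\label{it:vertical} $p_s^*K_{Y_s}$ and the exceptional divisors of $p_s$ are pulled back from $Z'$, and the exceptional divisors do not depend on $s$;
\item\label{it:dimzero} if $\dim T=0$, there is a dominant rational map $\pi\colon X\dashrightarrow \cT$ with $f_s=p_s\circ\pi$ for all $s$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the common quotient.}
By Lemma~\ref{lem:bounded}, we may assume that $\kappa=f_s^*K_{Y_s}\in N^1(X)$ does not depend on $s$. For an infinite subset $S'\subset S$, let $e(S')$ be the maximum of $e(\Sigma)$ over the finite subsets $\Sigma\subset S'$. Replace $S$ by an infinite subset for which this number is minimal, and let $\pi\colon X^0\to Z$ be the quotient by a finite subset realizing it. Then:
\begin{equation}\label{eq:stable}
\begin{gathered}
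\text{every infinite subset of $S$ contains a finite subset $\Sigma$}\\
\text{such that the general fibre of $\pi$ is a $\Sigma$-class.}
\end{gathered}
\end{equation}
For each $s$, the general fibre of $\pi$ is a union of fibres of $f_s$. So, over a dense open subset $Z_s\subset Z$, the map $\pi$ factors through a smooth proper morphism from an open subset of $Y_s$ to $Z_s$.

Let $z\in Z$ be very general, and let $X_z$ and $Y_{s,z}$ be the fibres over it. By Lemma~\ref{lem:chain}, $\kappa$ is numerically trivial on $X_z$, so $K_{Y_{s,z}}\equiv0$. Apply Proposition~\ref{prop:rigid} to the fibrations $X_z\to Y_{s,z}$. After shrinking $S$, their compositions with the reductions define the same foliation. Any finite number of these compositions then have the same general fibres, which are unions of fibres of the corresponding $f_s$. By \eqref{eq:stable}, such a fibre is all of $X_z$. Thus $Y_{s,z}$ is an \'etale quotient of an abelian variety.

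This property is characterized by the vanishing of $c_1$ and $c_2$, so it holds for the geometric generic fibre too. We apply Proposition~\ref{prop:descent} over $K=\C(Z)$ and keep its notation. If $\dim T=0$, we take $K'=K$ and $\tilde X=X_K$. Let $Z'$ be a smooth projective model of $K'$, and spread out $\tilde X$, $P$ and $T$ over a dense open subset of $Z'$.

Let $\Sigma$ be as in \eqref{eq:stable}. By the last assertion of Proposition~\ref{prop:descent}, $\Sigma$-chains in a general fibre of $\pi$ lift to its cover. The points joined to a given one by lifted chains of a fixed large length thus form a closed set which surjects onto that fibre. As the cover is irreducible and finite, this set is the whole cover. Therefore:
\begin{equation}\label{eq:connected}
\begin{gathered}
\text{for general $z\in Z'$, any two points of $\tilde X_z$ are joined}\\
\text{by a chain of fibres of the maps $\tilde X_z\to T_{s,z}$, for $s\in\Sigma$.}
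\end{gathered}
\end{equation}

\emph{Step 2: $T$ does not degenerate.}
We show that the monodromy of $T$ around any prime divisor of $Z'$ has finite order. Take a smooth projective curve $C\subset Z'$ through a very general point, meeting the divisor transversally at a general point $0$. Let $\cX\to C$ be a smooth projective model of the restriction of $\tilde X$, equipped with a morphism to $X$, whose fibre $\cX_0$ has simple normal crossing support. The Stein factorization of $\cX\to Y_s\times C$ gives a fibration $h_s\colon\cX\to\cY_s$ over $C$. For general $t$, the fibre $\cY_{s,t}$ is $T_{s,t}$.

For small $t\neq0$, put $J=H_1(\cX_t,\Q)=H_1(P_t,\Q)$ and $J_s=H_1(B_{s,t},\Q)$. The local monodromy $\mathsf m$ preserves each $J_s$. The subspace $J_s$ is the image of the first homology of a general fibre $F$ of $\cX_t\to T_{s,t}$. Indeed, let $B'\subset B_{s,t}$ be the abelian subvariety generated by the differences of points of $F$. Then $\cX_t\to P_t/B'$ factors rationally through $T_{s,t}$, which forces $B'=B_{s,t}$.

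Stratify $\cX_0$ into connected strata according to the components passing through a point. Call a stratum \emph{$s$-dominant} if its image is dense in a component of $\cY_{s,0}$. Choose an infinite subset $S'\subset S$ on which the set of dominant strata is constant, and put $J_\infty=\bigcap_{s\in S'}J_s$. By \eqref{eq:connected}, the map from $\cX_t$ to $P_t/\sum_{s\in S'} B_{s,t}$ is constant, so
\begin{equation}\label{eq:sum}
\sum_{s\in S'}J_s=J .
\end{equation}

At a general point of a component of $\cY_{s,0}$, the map $\cY_s\to C$ is a power of a local coordinate. Its Milnor fibre is then a disjoint union of balls. Hence the first homology of the Milnor fibre of $\cX\to C$ at a general point of a dominant stratum maps into $J_s$. By local triviality, this holds at every point of the stratum. It holds for every $s\in S'$, so the image lies in $J_\infty$.

Fix $s\in S'$ and a general point $y$ of a component of $\cY_{s,0}$. The compact set $\Phi=h_s^{-1}(y)$ meets only dominant strata. The nearby cycles of $\cX\to C$ give an exact sequence
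\[
0\to H^1(\Phi,R^0\Psi\Q)\to\mathbb H^1(\Phi,R\Psi\Q)\to H^0(\Phi,R^1\Psi\Q).
\]
By proper base change, the middle term is $H^1(h_s^{-1}(O)\cap\cX_t,\Q)$, where $O$ is a small ball around $y$ and $t$ is small. Let $\eta\in H^1(\cX_t,\Q)$ vanish on $J_\infty$. Its restriction to the middle term maps to zero on the right, so it comes from the left-hand term. There $\mathsf m^k$ acts trivially, where $k$ is the least common multiple of the multiplicities of $\cX_0$. The set $h_s^{-1}(O)\cap\cX_t$ contains general fibres $F$, so $(\mathsf m^k-1)\eta$ vanishes on $J_s$. This holds for all $s\in S'$, and \eqref{eq:sum} gives $\mathsf m^k\eta=\eta$.

In particular $\mathsf m^k$ is trivial on $H^1(T_{s,t},\Q)$ for $s\in S'$, hence on $H^1(T_t,\Q)$. Since the $3$-torsion is rational, $\mathsf m$ itself is trivial there. The local system of $T$ therefore extends to the manifold $Z'$. By Grothendieck's theorem \cite[Corollaire~4.2]{Gro66}, $T$ extends to an abelian scheme $\cT\to Z'$, which is projective as $Z'$ is smooth.

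\emph{Step 3: the maps $p_s$ are morphisms.}
The isomorphisms $T_s\cong T$ give rational maps $p_s\colon\cT\dashrightarrow Y_s$ satisfying \ref{it:field} and \ref{it:dimzero}. Choose a smooth projective model $X'$ of $\tilde X$, with morphisms $q\colon X'\to X$ and $X'\to Z'$. The maps $\tilde X\to T_s\cong T$ extend to morphisms $g_s\colon X'\to\cT$, because the fibres of $\cT\to Z'$ contain no rational curves. We have $p_s\circ g_s=f_s\circ q$.

By flattening, we can replace $Z'$ with a higher smooth model, $\cT$ with its pull-back, and $X'$ with the normalized main component of its pull-back, so that $X'\to Z'$ is equidimensional. This morphism is then universally open, so every component of $X'\times_{Z'}X'$ dominates $Z'$. The pairs joined by chains of bounded length form a closed set. Hence \eqref{eq:connected} holds for \emph{every} fibre of $X'\to Z'$, with the maps $g_s$.

Let $\Phi_s\subset\cT$ be the indeterminacy locus of $p_s$; it has codimension at least two. The graph of $p_s$ is the blow-up of an ideal with cosupport $\Phi_s$, and $X'$ maps onto this graph. So $g_s^{-1}(\Phi_s)$ is a union of $g_s$-exceptional divisors. The class $g_s^*K_{\cT}$ does not depend on $s$, since $K_{\cT}$ is pulled back from $Z'$. By Lemma~\ref{lem:bounded}, applied to a resolution of $X'$, we may shrink $S$ so that $D=g_s^{-1}(\Phi_s)$ does not depend on $s$.

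Now $D$ is a union of fibres of every $g_s$. It is therefore a union of fibres of $X'\to Z'$. If $D$ were non-empty, it would be the preimage of a divisor of $Z'$, and $\Phi_s=g_s(D)$ would be a divisor of $\cT$. Hence $D$ is empty, and $p_s$ is a morphism.

\emph{Step 4: the exceptional divisors.}
The morphism $p_s$ is \'etale along $T$. Its ramification divisor is thus pulled back from $Z'$, and so are its exceptional divisors and the class $p_s^*K_{Y_s}$. The corresponding class on $Z'$ pulls back to $q^*\kappa$ on $X'$, so it does not depend on $s$. By Lemma~\ref{lem:bounded}, applied to $\cT$, we can shrink $S$ so that \ref{it:vertical} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:severi}]
Suppose that there is an infinite sequence of such fibrations with pairwise non-isomorphic bases $Y_s$. Apply Proposition~\ref{prop:structure}. By \ref{it:field}, the morphisms $p_s$ differ by birational maps between the $Y_s$. By \ref{it:vertical} and Corollary~\ref{cor:genfinite}, one of these birational maps, between two distinct members, is a finite morphism. It is then an isomorphism, a contradiction.
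\end{proof}

\section{Further remarks and results}\label{sec:further}

We first show that the hypotheses of Theorem~\ref{thm:severi} are needed. We then turn to the finiteness of the fibrations.

\subsection{The hypotheses}

\subsubsection*{Connected fibres}
An elliptic curve is isogenous to infinitely many pairwise non-isomorphic elliptic curves. So Theorem~\ref{thm:severi} fails for arbitrary surjective morphisms.

\subsubsection*{Smoothness of the base}
By \cite[Theorems 1.2 and 1.3]{LL26}, there are smooth surfaces of Kodaira dimension $0$ and $1$ with birational morphisms onto infinitely many pairwise non-isomorphic klt surfaces. So neither theorem extends to $\Q$-factorial klt bases. We do not know whether Theorem~\ref{thm:severi} extends to $\Q$-factorial terminal ones.

\subsubsection*{The bound on the degree}
Let $X$ be the blow-up of $\IP^2$ at nine very general points, and let $C\subset X$ be the anticanonical elliptic curve. The restriction $\Pic(X)\to\Pic(C)$ is injective. Each of the infinitely many $(-1)$-curves $E$ can be contracted to give a del Pezzo surface $Y_E$ of degree one, which contains $C$. The image of $K_{Y_E}^\perp$ in $\Pic^0(C)$ determines $E$.

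The anticanonical pencil of $Y_E$ has irreducible members and $j(C)\neq0,1728$, so the pencil is not isotrivial. Only finitely many of its members are isomorphic to $C$. Hence a given isomorphism class of surfaces occurs for finitely many $E$, and $X$ has infinitely many non-isomorphic smooth bases.

\subsection{Finiteness of the fibrations}
The square of an elliptic curve has infinitely many inequivalent fibrations onto that curve. The next statement shows that bases with \'etale self-covers are the only obstruction.

\begin{prop}\label{prop:endo}
Let $f_s\colon X\to Y_s$ be infinitely many pairwise inequivalent fibrations onto manifolds, all satisfying \eqref{eq:degree}. Then some $Y_s$ has a finite \'etale endomorphism of degree greater than one.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:structure}. As in the proof of Theorem~\ref{thm:severi}, two of the $p_s$ differ by an isomorphism of their targets. If $\dim T=0$, the same is true of the corresponding $f_s$ by \ref{it:dimzero}, contrary to the assumption. So $\dim T>0$.

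By Lemma~\ref{lem:commute} with $\rho=1$, the map $x\mapsto(1+N)x-t$ of $T$ commutes with $G$. It extends to a finite \'etale morphism $\phi\colon\cT\to\cT$ over $Z'$, of degree greater than one. Fix $s$ and write $p=p_s$ and $Y=Y_s$. By \ref{it:field}, there is a rational self-map $\psi$ of $Y$ with $p\circ\phi=\psi\circ p$, and $\deg\psi=\deg\phi$.

By \ref{it:vertical}, the morphisms $p\circ\phi^i$ have the same exceptional divisors. By Corollary~\ref{cor:genfinite}, some iterate $\psi^k$ with $k\geq1$ is a finite morphism. The class $p^*K_Y$ is pulled back from $Z'$, so it is fixed by $\phi^*$. Thus $(\psi^k)^*K_Y\equiv K_Y$. The ramification divisor of $\psi^k$ is therefore zero, and $\psi^k$ is \'etale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defranchis}]
Suppose that a projective manifold has a finite \'etale endomorphism of degree $\delta>1$. Its fundamental group is isomorphic to a proper subgroup of itself, so it is infinite. Each of its Chern numbers equals $\delta$ times itself, so it is zero. Items \ref{it:pi1} and \ref{it:chern} thus follow from Proposition~\ref{prop:endo}.

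In item \ref{it:bir}, the divisors $K_X$ and $K_Y$ are pseudo-effective, and $K_X=f^*K_Y+\sum a_EE$ with $a_E>0$ for every exceptional divisor $E$. By \cite[Lemma~III.5.14]{Nak04}, each such $E$ is a component of the negative part $N_\sigma(K_X)$, which has finitely many components. An infinite family of such morphisms would therefore contain infinitely many members with the same exceptional divisors. By Corollary~\ref{cor:genfinite}, two of them would be equivalent.
\end{proof}

\end{document}
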